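\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fO}{\mathfrak{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ext}{{\textstyle\bigwedge}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Cok}{Cok}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\tr}{tr}
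\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\ord}{ord}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}

\title[Fitting ideals of minus class groups]{Fitting ideals of minus class groups: roots of unity and the prime $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{class groups, Fitting ideals, CM-fields, roots of unity}
\subjclass[2010]{11R29}

\begin{document}

\begin{abstract}
Let $K/k$ be a finite abelian CM-extension. We determine the Fitting ideal of the minus quotient of the ideal class group of $K$, and of its $T$-ray class groups. The result is unconditional, includes the $2$-component, and assumes nothing about roots of unity or ramification. Outside a single maximal ideal above $2$ we put it in closed form. Besides the local factors of Atsuta and Kataoka, the formula contains new ones built from invariants of local Brauer classes.
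\end{abstract}

\maketitle

\section{Introduction}

Let $K/k$ be a finite abelian extension, where $k$ is totally real and $K$ is a CM-field. The class number formula expresses the size of the minus part of the class group $\Cl_K$ by $L$-values at $s=0$. One would like a similar expression for its Fitting ideal as a Galois module. For $k=\Q$ this was found, away from $2$, by Kurihara and Miura \cite{KM}.

Over a general base field, the roots of unity of $K$ are an obstacle. For the Pontryagin dual of the class group, Greither \cite{Gre} assumed them to be cohomologically trivial, while Kurihara \cite{Kur21} and Dasgupta--Kakde \cite{DK} avoided them by passing to a ray class group $\Cl_K^T$. Without the dual, Atsuta and Kataoka \cite[Theorems 1.1 and 1.4]{AK} computed the Fitting ideal of the minus part of $\Cl_K^T$ under three restrictions: the equivariant Tamagawa number conjecture (eTNC) is assumed, $2$ is inverted, and no non-trivial root of unity is congruent to $1$ at all primes above $T$. They recorded the case of $\Cl_K$ itself as an open problem.

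The first restriction has since disappeared. The minus part of eTNC was proved by Bullach--Burns--Daoud--Seo \cite{BBDS} away from $2$, and by Dasgupta--Kakde--Silliman \cite{DKS} in general. As for the third, Kurihara \cite{Kur11} had treated a special case of the Teichm\"uller component. Recently Popescu and Yin \cite[Corollary 1.6]{PY} obtained the $p$-part for $\Cl_K$ when $p$ is odd and $\mu_p\subset K$, provided that no prime whose ramification index is divisible by $p$ splits completely in $k(\mu_p)$. In their situation the answer is the ideal of Atsuta and Kataoka multiplied by the annihilator of the roots of unity.

Here we remove the two remaining restrictions. In general that product is too small, and we identify the missing generators. The precise statements follow.

\subsection{Description of the Fitting ideal}\label{ss:1}

Let $j\in G=\Gal(K/k)$ be the complex conjugation, and put
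\[
\Lambda=\Z[G],\qquad R=\Lambda/(1+j),\qquad Q=\Q\otimes R .
\]
For a $\Lambda$-module $M$ we put $M_-=M/(1+j)M$, so $M_-[1/2]$ is the minus component used in \cite{AK}. In formulas for fractional ideals of $R$, elements of $\Q[G]$ are tacitly mapped to $Q$.

For a place $v$ of $k$, let $D_v\subset G$ be the decomposition group and $\II_v=\Ker(\Lambda\to\Z[G/D_v])$. If $v$ is finite, let $I_v$ be the inertia group, $\varphi_v\in D_v/I_v$ the arithmetic Frobenius, and $q_v$ the norm of $v$. We put
\[
\nu_{I_v}=\sum_{\sigma\in I_v}\sigma,\qquad e_v=\frac{\nu_{I_v}}{\#I_v},\qquad \varepsilon_v=1-e_v\varphi_v^{-1}.
\]

Let $T$ be \emph{any} finite set, possibly empty, of finite primes of $k$ that are unramified in $K$. Let $\Cl_K^T$ be the ray class group modulo the product of the primes above $T$. Using the primitive $L$-functions, we define $\omega_T\in Q^\times$ by
\[
\psi(\omega_T)=L(0,\psi^{-1})\prod_{v\in T}\bigl(1-q_v\psi(\varphi_v)^{-1}\bigr)
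\]
for all odd characters $\psi$ of $G$. Let $\mu$ be the group of roots of unity of $K$, and $\mu_T$ the subgroup of those congruent to $1$ at all primes above $T$. Their annihilators in $\Lambda$ are denoted by $\fa\subset\fa_T$. We fix an embedding of groups $\iota:\mu\to\Q/\Z$.

Next we recall the lattices of Ritter and Weiss \cite{RW}. For finite $v$, put
\[
W_v=\{(x,y)\in\II_v\oplus\Z[G/I_v]\mid \bar x=(1-\varphi_v^{-1})y\},\qquad
\lambda_v(x,y)=(1-e_v)x+e_vy .
\]
For infinite $v$, put $W_v=\II_v=(1-j)\Lambda$ and $\lambda_v(x)=x$. In both cases $\lambda_v$ induces $Q\otimes_\Lambda W_v\simeq Q$.

Choose a finite set $S$ of places, disjoint from $T$, which contains the infinite and the ramified places and whose decomposition groups generate $G$. The sum of the $x$-coordinates maps $\bigoplus_{v\in S}W_v$ onto the augmentation ideal $\Delta G$. Let $W_S$ be its kernel. Fixing an infinite place $v_0$, we obtain an isomorphism
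\[
\lambda_S=(\lambda_v)_{v\in S\setminus\{v_0\}}:Q\otimes_\Lambda W_S\simeq Q^r,\qquad r=\#S-1 .
\]
Take any presentation $0\to N\to\Lambda^{r+d}\to W_S\to0$, and elements $f_1,\dots,f_r\in Q^{r+d}$ which map to the standard basis of $Q^r$. For $y_1,\dots,y_d\in N$ we put
\begin{equation}\label{eq:br}
[y_1\wedge\dots\wedge y_d]=\det(f_1,\dots,f_r,y_1,\dots,y_d)\in Q .
\end{equation}

So far only finite group theory has been used. The one further ingredient is a trace map
\[
\tr:\Ext^1_\Lambda(W_S,\mu)\to\Q/\Z,
\]
a sum of invariants of local Brauer classes (Definition \ref{def:tr}). For $\phi\in\Hom_\Lambda(N,\mu)$, let $\xi_\phi$ be the push-out of the presentation along $\phi$. Since $\Lambda/\fa=\Z/(\#\mu)$, the finite groups $\Hom_\Lambda(N,\mu)$ and $N/\fa N$ are dual to each other. Hence there is $c\in N$, unique modulo $\fa N$, such that
\begin{equation}\label{eq:c}
\tr(\xi_\phi)=\iota(\phi(c))\qquad\text{for all }\phi .
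\end{equation}
Our first main theorem is proved in \S\ref{sec:global}.

\begin{thm}\label{thm:1}
For every finite abelian CM-extension $K/k$ and every $T$ as above,
\[
\Fitt_R\bigl((\Cl_K^T)_-\bigr)=\omega_T\Bigl(\fa_T\,\bigl[\ext^dN\bigr]+\bigl[c\wedge\ext^{d-1}N\bigr]\Bigr).
\]
The last term is understood to be zero if $d=0$.
\end{thm}

If $\mu_T=1$, the term containing $c$ is redundant, and the theorem extends \cite[Theorem 1.1]{AK} to the $2$-component. If $T=\emptyset$, it describes the ordinary class group.

As in \cite{Gre,Kur21,AK}, the proof starts from a map $V\to W_S$ (for large $S$) with cokernel $\Cl_K^T$, where $V$ is cohomologically trivial and the determinant is given by eTNC. In our setting $V$ has torsion $\mu_T$ and need not be projective. However, it is locally defined by a single relation. This produces one new family of minors, which depends only on the image $c$ of that relation in $N$. We then identify $c$ by class field theory.

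\subsection{Computation of the local factors}\label{ss:2}

Let $v$ be a finite prime of $k$ and $w$ a prime of $K$ above it. Let $\Gamma_v\subset\Gal(K_w^{\rm ur}/k_v)$ be the abelian group of elements which induce an integral power of the Frobenius on $k_v^{\rm ur}$. Choose a decomposition
\[
\Gamma_v=\langle\sigma_0\rangle\times I_v,\qquad I_v=\langle\sigma_1\rangle\times\dots\times\langle\sigma_s\rangle,
\]
where $\sigma_0$ induces the \emph{inverse} of the arithmetic Frobenius. Put $\tau_i=\sigma_i-1\in\Lambda$, so that $\II_v=(\tau_0,\dots,\tau_s)$. For $l\ge1$, let $n_l$ be the order of $\sigma_l$ and put $\nu_l=1+\sigma_l+\dots+\sigma_l^{n_l-1}$. For $L\subset\{1,\dots,s\}$ put $\nu_L=\prod_{l\in L}\nu_l$.

A group extension $E$ of $\Gamma_v$ by the Galois module $\mu$ has a class in $H^2(\Gamma_v,\mu)=H^2(K_w^{\rm ur}/k_v,\mu)$. It therefore defines a Brauer class of $k_v$, with invariant $\inv_v(E)\in\Q/\Z$. By Lemma \ref{lem:pres} there are integers $a_l$ and $b_{il}$ such that
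\begin{equation}\label{eq:ab}
\inv_v(E)=\sum_{1\le l\le s}a_l\,\iota(u_l^{n_l})+\sum_{0\le i<l\le s}b_{il}\,\iota(u_iu_lu_i^{-1}u_l^{-1})
\end{equation}
for every $E$ and all lifts $u_i\in E$ of the $\sigma_i$. We fix any such integers.

\begin{defn}\label{def:AC}
Put $b_{li}=-b_{il}$, $b_{ll}=0$, and
\[
c_l=a_l\nu_l+\sum_{i=0}^sb_{il}\tau_i\qquad(0\le l\le s),
\]
where the term $a_l\nu_l$ is omitted for $l=0$. With $L$ running over subsets of $\{1,\dots,s\}$, we define
\begin{align*}
\cA_v&=(\nu_{I_v})+\varepsilon_v\sum_{\#L\le s-1}\nu_L\,\II_v^{\,s-1-\#L},\\
\cC_v&=\bigl(b_{0l}\,\varepsilon_v\,\nu_{\{1,\dots,s\}\setminus\{l\}}-a_l\nu_{I_v}\bigm|1\le l\le s\bigr)\\
&\qquad+\varepsilon_v\sum_{\#L\le s-2}\nu_L\,(c_i\mid 0\le i\le s,\ i\notin L)\,\II_v^{\,s-2-\#L}.
\end{align*}
\end{defn}

We have $\cC_v\subset\cA_v$, and $\cA_v$ is the local factor of \cite[Theorem 1.4]{AK}.

\begin{eg}
If $s=1$, then $\cA_v=(\nu_{I_v},\varepsilon_v)$ and $\cC_v=(b_{01}\varepsilon_v-a_1\nu_{I_v})$. If $s=2$, then
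\[
\cC_v=(b_{01}\varepsilon_v\nu_2-a_1\nu_{I_v},\ b_{02}\varepsilon_v\nu_1-a_2\nu_{I_v})+\varepsilon_v(c_0,c_1,c_2).
\]
\end{eg}

Let $\fm_2$ be the maximal ideal of $R$ generated by $2$ and $\Delta G$. The second main theorem is proved in \S\ref{sec:local}.

\begin{thm}\label{thm:2}
After localization at any maximal ideal of $R$ other than $\fm_2$, and in particular over $R[1/2]$, we have
\[
\Fitt_R\bigl((\Cl_K^T)_-\bigr)=\frac{\omega_T}{2^{[k:\Q]}}\Bigl(\fa_T\prod_v\cA_v+\sum_v\cC_v\prod_{v'\ne v}\cA_{v'}\Bigr).
\]
Here $v$ and $v'$ run over the finite primes ramified in $K/k$.
\end{thm}

For $T=\emptyset$ this solves the problem left open in \cite{AK}. At $\fm_2$ we do not obtain a decomposition into local factors, and the answer there is the determinantal formula of Theorem \ref{thm:1}.

The factors $\cC_v$ can be made more concrete. Write $\mu(p)$ for the $p$-part of $\mu$.

\begin{prop}\label{prop:const}
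Let $p$ be odd, and consider the formula of Theorem \ref{thm:2} over $\Z_p\otimes R$.
\begin{itemize}
\item[(1)] If $\mu_p\not\subset k_v$ or $p\nmid\#I_v$, then $\cC_v$ may be replaced by $0$.
\item[(2)] If $v\nmid p$, then $\cC_v$ may be replaced by $(1-q_ve_v\varphi_v^{-1})$.
\item[(3)] Suppose $\mu(p)\subset k_v$. Let $\chi_i:\Gamma_v\to\Z/n_i\Z$ be the coordinates dual to the $\sigma_i$, where $n_0=0$, and let $\rec_v$ be the reciprocity map of $k_v$. Then one may use any integers $a_l$, $b_{il}$ such that, for all $\zeta\in\mu(p)$,
\[
a_l\,\iota(\zeta)=\frac{\chi_l(\rec_v\zeta)}{n_l},\qquad
b_{il}\,\iota(\zeta)=\inv_v(\zeta^{\chi_i\cup\chi_l})\quad\text{if }\zeta^{n_i}=\zeta^{n_l}=1 .
\]
Thus the constants are Hilbert symbols.
\end{itemize}
\end{prop}

The element in (2) is the factor by which Dasgupta and Kakde \cite{DK} smooth at ramified primes. Under the hypothesis of Popescu and Yin, (1) applies to every $v$, and we recover their formula for the initial Fitting ideal.

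\subsection{Consequences for the ordinary class group}

We write $\omega=\omega_\emptyset$. The following corollaries are proved in \S\ref{sec:appl}.

\begin{cor}\label{cor:1}
Let $p$ be an odd prime with $\mu_p\subset K$. We work over $\Z_p\otimes R$.
\begin{itemize}
\item[(1)] Suppose that no prime $v\mid p$ with $\mu_p\subset k_v$ is wildly ramified in $K$. (This holds if $p$ is unramified in $k$.) Then
\[
\Fitt\bigl((\Z_p\otimes\Cl_K)_-\bigr)=\omega\Bigl(\fa\prod_v\cA_v+\sum_{v\nmid p}(1-q_ve_v\varphi_v^{-1})\prod_{v'\ne v}\cA_{v'}\Bigr).
\]
\item[(2)] Whenever $p\mid\#I_v$ for some $v\nmid p$, the Fitting ideal of $(\Z_p\otimes\Cl_K)_-$ is strictly larger than $\omega\fa\prod_v\cA_v$.
\end{itemize}
\end{cor}

At wild primes the formula sees more than the inertia group and the Frobenius. This is already visible in degree $p$.

\begin{cor}\label{cor:2}
Let $p$ be odd. Suppose that $K\supset k(\mu_p)$, $[K:k(\mu_p)]=p$, and $\mu_{p^2}\not\subset K$. Let $\psi$ be the product of the Teichm\"uller character and a character of $G$ of order $p$. Regard $\OO=\Z_p[\mu_p]$ as a $\Lambda$-algebra via $\psi$. Then
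\[
\operatorname{length}_\OO(\OO\otimes_\Lambda\Cl_K)=\ord_\OO L(0,\psi^{-1})+\eta .
\]
Here $\eta=0$ if there is a finite prime $v$ such that $\mu_p\subset k_v$ and $K_w$ is generated over $k_v$ by a $p$-th root of a uniformizer, and $\eta=1$ otherwise.
\end{cor}

\section{Fitting ideals and extension classes}\label{sec:alg}

This section is purely algebraic. Its constructions commute with localization at a maximal ideal of $\Lambda$ containing $1+j$, and its results hold equally over such a localization.

\subsection{The bracket}

Let $M$ be a finitely generated $\Lambda$-module with an isomorphism $\lambda:Q\otimes_\Lambda M\simeq Q^r$ and a presentation
\begin{equation}\label{eq:pres}
0\to N\to F=\Lambda^{r+d}\to M\to0 .
\end{equation}
The ring $Q$ is a product of fields and is flat over $\Lambda$, so $Q\otimes N$ is free of rank $d$. Hence a determinant involving more than $d$ vectors from $N$ vanishes in $Q$. It follows that \eqref{eq:br} gives a well-defined bracket, and that for all $f_i\in Q\otimes F$ and $y_i\in N$,
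\begin{equation}\label{eq:det}
\det(f_1,\dots,f_r,y_1,\dots,y_d)=\det(\lambda f_1,\dots,\lambda f_r)\,[y_1\wedge\dots\wedge y_d].
\end{equation}
Replacing $\lambda$ by $U\lambda$ with $U\in{\rm GL}_r(Q)$ divides the bracket by $\det U$. For $c\in N$ we put
\[
\cA(M,\lambda)=\bigl[\ext^dN\bigr],\qquad\cC(M,\lambda,c)=\bigl[c\wedge\ext^{d-1}N\bigr].
\]
For an ideal $\fa'$, the sum $\fa'\cA(M,\lambda)+\cC(M,\lambda,c)$ depends on $c$ only modulo $\fa'N$.

\begin{lem}\label{lem:br}
\begin{itemize}
\item[(1)] If $g:\Lambda^r\to M$ becomes an isomorphism over $Q$, then
\[
\Fitt_R(\Cok(g)_-)=\det(\lambda g)\,\cA(M,\lambda).
\]
In particular, $\cA(M,\lambda)$ does not depend on the presentation.
\item[(2)] For a direct sum of data $(M_i,\lambda_i,c_i)$ and of their presentations, we have $\cA=\prod_i\cA_i$ and $\cC=\sum_i\cC_i\prod_{i'\ne i}\cA_{i'}$, with the evident notation.
\end{itemize}
\end{lem}

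\begin{proof}
(1) The relations of $\Cok(g)$ in $F$ are generated by $N$ and $r$ further vectors. A minor which is non-zero in $R\subset Q$ uses all of these $r$ vectors, so \eqref{eq:det} gives the claim.

(2) It is enough to consider wedge products $y$ of elements of the individual $N_i$. Such a product vanishes over $Q$ if it has more than $d_i$ factors from some $N_i$. In degree $d$ it must therefore have exactly $d_i$ factors from each $N_i$. In degree $d-1$ it lacks one factor for exactly one $i$, and then $c\wedge y=c_i\wedge y$ over $Q$. In both cases the determinant is block diagonal.
\end{proof}

\subsection{Cohomologically trivial modules with cyclic torsion}

Let $V$ be a finitely generated cohomologically trivial $\Lambda$-module whose $\Z$-torsion is a submodule $\mu'$ of $\mu$, with annihilator $\fa'$. Taking the coefficient of $1\in G$ identifies $\Hom_\Lambda(V,\Q[G]/\Lambda)$ with $\Hom(V,\Q/\Z)$. Restriction to $\mu'$ then gives
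\[
\Ext^1_\Lambda(V,\Lambda)=\Hom(\mu',\Q/\Z)\simeq\Lambda/\fa',
\]
where $(\sigma f)(x)=f(\sigma x)$ and $\iota|_{\mu'}$ is a generator. Since $V$ has projective dimension at most one, for every $\Lambda$-module $X$ we obtain
\[
\Ext^1_\Lambda(V,X)=X\otimes_\Lambda\Hom(\mu',\Q/\Z),
\]
naturally in $V$ and $X$. When $\mu'=\mu$, evaluation defines a homomorphism
\[
t_V:\Ext^1_\Lambda(V,\mu)=\mu\otimes_\Lambda\Hom(\mu,\Q/\Z)\to\Q/\Z .
\]

The next proposition is the algebraic core of the paper. For free $M$ it is a form of the Hilbert--Burch theorem.

\begin{prop}\label{prop:key}
Let $\Psi:V\to M$ become an isomorphism over $Q$. Write the pull-back of \eqref{eq:pres} along $\Psi$ as $c\otimes\iota|_{\mu'}\in\Ext^1_\Lambda(V,N)$ with $c\in N$. Then
\[
\cA(V,\lambda\Psi)\,\Fitt_R(\Cok(\Psi)_-)=\fa'\cA(M,\lambda)+\cC(M,\lambda,c).
\]
\end{prop}

\begin{proof}
We may localize. As $\Ext^1_\Lambda(V,\Lambda)$ is cyclic, a minimal free resolution of $V$ has at most one relation. Adding a trivial summand if necessary, we obtain a resolution
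\[
0\to\Lambda\xrightarrow{\ z\ }\Lambda^{r+1}\to V\to0,\qquad z=(z_0,\dots,z_r),
\]
in which the $z_i$ generate $\fa'$. After multiplying $z$ by a unit, the class of this resolution is $\iota|_{\mu'}$. Lift $\Psi$ to a map $\Lambda^{r+1}\to F$, and let $f_0,\dots,f_r$ be the images of the basis. Then $c'=\sum z_if_i$ lies in $N$, and the pull-back of \eqref{eq:pres} is $c'\otimes\iota|_{\mu'}$. So $c'\equiv c$ modulo $\fa'N$, and we may assume $c=c'$.

Put $\Delta_i=(-1)^{r-i}\det(\lambda f_0,\dots,\widehat{\lambda f_i},\dots,\lambda f_r)$. These elements generate the unit ideal of $Q$. The ideal $\cA(V,\lambda\Psi)$ is generated by the bracket $\beta$ of $z$, and \eqref{eq:det} for $V$ gives $z_i=\beta\Delta_i$.

We have $\Cok(\Psi)=F/(N+\sum\Lambda f_i)$, and a non-zero minor uses either $r$ or $r+1$ of the $f_i$. Those of the first kind are $\pm\Delta_i[y]$ with $y\in\ext^dN$. After multiplication by $\beta$ they generate $\fa'\cA(M,\lambda)$. Those of the second kind are $D=\det(f_0,\dots,f_r,y)$ with $y\in\ext^{d-1}N$. For every $i$,
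\[
\Delta_i\beta D=z_iD=(-1)^{r-i}\det(f_0,\dots,\widehat{f_i},\dots,f_r,c,y)=\Delta_i[c\wedge y].
\]
Hence $\beta D=[c\wedge y]$, and the proposition follows.
\end{proof}

\section{Fitting ideals of class groups}\label{sec:global}

We now prove Theorem \ref{thm:1}, with the notation of \S\ref{ss:1}. Different sign conventions for connecting maps can only replace $c$, or its local counterparts, by their negatives. This affects none of our ideals, and we ignore such overall signs.

\subsection{Review of the Ritter--Weiss sequence}

Let $\cG\to G$ be a group homomorphism with kernel $\mathcal H$ and image $D$. Put $Y(\cG)=\Lambda\otimes_{\Z[\cG]}\Delta\cG$, where $\Delta\cG$ is the augmentation ideal, and write $\langle\gamma\rangle=1\otimes(\gamma-1)$. We identify $\Lambda$-homomorphisms on $Y(\cG)$ with crossed homomorphisms on $\cG$. There is a natural exact sequence
\begin{equation}\label{eq:Y}
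0\to\Ind_D^G\mathcal H^{\rm ab}\to Y(\cG)\to\Ind_D^G\Delta D\to0 .
\end{equation}
This is the translation from group extensions to module extensions used in \cite{RW}.

Extend each place $v$ of $k$ to $\bar k$, and let $w$ be the resulting place of $K$. Let $\cW_v$ and $\cW$ be the relative Weil groups of $K_w/k_v$ and $K/k$. There are homomorphisms $\cW_v\to\cW$ covering $\Gal(K_w^{\rm ab}/k_v)\to\Gal(K^{\rm ab}/k)$; see \cite[\S1]{Tat}. The modules $V_v=Y(\cW_v)$ and $\fO=Y(\cW)$ are the cohomologically trivial modules attached to the fundamental classes.

For infinite $v$ put $\Gamma_v=D_v$. For all $v$, the group $\Gamma_v$ is a quotient of $\cW_v$, and $Y(\Gamma_v)=W_v$. For finite $v$ this identification is
\begin{equation}\label{eq:W}
\langle\sigma_0\rangle\mapsto(\tau_0,-1),\qquad\langle\sigma_l\rangle\mapsto(\tau_l,0)\quad(l\ge1).
\end{equation}
It sends a uniformizer of $K_w$ to $(0,\sum_{\sigma\in D_v/I_v}\sigma)$, so it is bijective by \eqref{eq:Y}. This is the normalization of \cite{Kur21,DKS}.

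Let $S'\supset S$ be finite. For unramified $v$, the coordinate $y$ identifies $W_v$ with $\Lambda$. Hence
\begin{equation}\label{eq:split}
W_{S'}\simeq W_S\oplus\Lambda^{S'\setminus S},
\end{equation}
and $\lambda_{S'}$ differs from $\lambda_S\oplus{\rm id}$ by a unipotent matrix.

We call $S'$ \emph{large for $T$} if $S'\cap T=\emptyset$ and the primes above $S'$ generate $\Cl_K^T$. Let $U_v$ and $U_v^1$ be the products of the local units and of the principal units above $v$. If $S'$ is large for $T$, the map
\[
\prod_{v\in S'}V_v\times\prod_{v\in T}U_v^1\times\prod_{v\notin S'\cup T}U_v\longrightarrow\fO
\]
is surjective. Its kernel $V_{S'}^T$ is finitely generated and cohomologically trivial, and the maps $V_v\to W_v$ induce an exact sequence
\begin{equation}\label{eq:RW}
0\to\OO_{K,T}^\times\to V_{S'}^T\xrightarrow{\ \Psi\ }W_{S'}\to\Cl_K^T\to0 .
\end{equation}
Here $\OO_{K,T}^\times$ is the group of units congruent to $1$ above $T$, embedded diagonally. See \cite{RW} and \cite[\S\S2.1--2.2]{Kur21}; the construction does not use the assumption $\mu_T=1$ made in the latter. By \eqref{eq:RW}, the torsion of $V_{S'}^T$ is $\mu_T$, and $\Psi$ becomes an isomorphism over $Q$.

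We write $V_{S'}=V_{S'}^\emptyset$. For $S'\subset S''$ there are inclusions $V_{S'}^T\subset V_{S'}\subset V_{S''}$, compatible with $\Psi$.

\subsection{The determinant}

We use eTNC in the following form. For a CM-field $K'$ with $k\subset K'\subset K$, let $f_{K'}$ be the map $\Psi$ for $K'/k$ followed by the map to $\Z[\Gal(K'/k)]^{S'\setminus\{v_0\}}$ which takes the coordinate $x$ at the places that are infinite or ramified in $K'$, and the coordinate $y$ at the others.

\begin{thm}[{\cite[Theorem 1]{DKS}}]\label{thm:DKS}
Suppose that $T$ contains two primes of different residue characteristics and that $S'$ is large for $T$. Then $(V_{S'}^T)_-$ is free over $R$. Given a basis, there is $u\in R^\times$ with the following property. For every $K'$, the determinant of $(f_{K'})_-$ in the induced basis is the image of $u$ times the $T$-modified Stickelberger element of $K'/k$, in which exactly the Euler factors at the primes ramified in $K'$ are omitted.
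\end{thm}

The basis is induced by the natural map from the module for $K$ to that for $K'$. This map covers the projections $(x,y)\mapsto(\bar x,\bar y)$ on the lattices $W_v$.

We return to an arbitrary $T$. Choose primes $v_1,v_2\notin S\cup T$ of different residue characteristics, and put $T'=T\cup\{v_1,v_2\}$.

\begin{prop}\label{prop:det}
If $S'$ is large for $T'$, then $\cA(V_{S'}^T,\lambda_{S'}\Psi)=\omega_T^{-1}R$.
\end{prop}

\begin{proof}
We first argue character by character, following \cite{Kur21}. Apply Theorem \ref{thm:DKS} to $T'$. Let $\psi$ be odd and let $K'$ be the fixed field of its kernel. Then $\psi(e_v)$ is $0$ if $v$ ramifies in $K'$ and $1$ otherwise. So $\lambda_{S'}\Psi$ and $f_{K'}$ have the same $\psi$-component, with determinant $\psi(u\omega_{T'})$. Hence the determinant of $\lambda_{S'}\Psi$ on $(V_{S'}^{T'})_-$ is $u\omega_{T'}$.

The module $V_{S'}^{T'}$ is torsion-free and cohomologically trivial, hence locally free. Moreover,
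\[
V_{S'}^T/V_{S'}^{T'}\simeq\bigoplus_{i=1,2}U_{v_i}/U_{v_i}^1\simeq\bigoplus_{i=1,2}\Lambda/(1-q_{v_i}\varphi_{v_i}^{-1}).
\]
Applying Lemma \ref{lem:br}(1) locally gives $(\omega_{T'}/\omega_T)R=\omega_{T'}\,\cA(V_{S'}^T,\lambda_{S'}\Psi)$.
\end{proof}

\subsection{The trace map}

The following is an adaptation of the usual cochain description of the Artin--Verdier trace, as used for example in \cite{Kim}. That trace also accounts for roots of unity in the statistics of unramified extensions \cite{SW}.

Choose embeddings $\mu\subset J^0$ and $Z:=J^0/\mu\subset J^1$, where the $J^i$ are finite direct sums of the injective $\Lambda$-module $\Q[G]/\Lambda$. We write $\delta$ for connecting maps, and $G_k$, $G_{k_v}$ for absolute Galois groups. Crossed homomorphisms on Galois groups are assumed continuous. Tate's theorem $H^2(K,\Q/\Z)=0$ (see \cite[\S6]{Ser}) and Shapiro's lemma give
\begin{equation}\label{eq:Tate}
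H^2(k,J^0)=0 .
\end{equation}

Let $\xi\in\Ext^1_\Lambda(W_S,\mu)$. Represent it by a map $W_S\to Z$, and extend this to a map $\bigoplus_{v\in S}W_v\to J^1$. We obtain crossed homomorphisms $z_v:\Gamma_v\to J^1$ for $v\in S$. Modulo $Z$ they come from a single crossed homomorphism $\alpha:G\to J^1/Z$. For $v\notin S$ we have $\Gamma_v\simeq\Z$, and we let $z_v:\Gamma_v\to J^1$ be any crossed homomorphism lifting $\alpha$. Since $J^1$ is torsion, each $z_v$ defines a crossed homomorphism on $G_{k_v}$.

The map $\alpha$ also lifts to a crossed homomorphism $z:G_k\to J^1$. Indeed, the obstruction lies in $H^2(k,Z)$. By \eqref{eq:Tate} and the Poitou--Tate theorem, this group injects into $H^3(k,\mu)=\bigoplus_{v\mid\infty}H^3(k_v,\mu)$. The obstruction vanishes at each infinite $v$, because $z_v$ is a local lift.

\begin{defn}\label{def:tr}
Each $z_v-z$ is a crossed homomorphism $G_{k_v}\to Z$, so $\delta(z_v-z)\in H^2(k_v,\mu)$. We put
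\[
\tr(\xi)=\sum_v\inv_v\delta(z_v-z).
\]
\end{defn}

If $v\notin S$ and $z$ is unramified at $v$, the term at $v$ is inflated from $H^2(\widehat\Z,\mu)=0$. So the sum is finite. Proposition \ref{prop:tr} will show that it is additive in $\xi$ and independent of the choices.

Let $S'$ be large for $\emptyset$ and let $v\in S'$. A crossed homomorphism $u$ from $G_{k_v}$ to a $\Lambda$-module factors through $\Gal(K_w^{\rm ab}/k_v)$, so it defines a homomorphism on $V_v$. Let $u^{(v)}$ be its composite with the projection $V_{S'}\to V_v$. Similarly, a crossed homomorphism $z$ on $G_k$ defines a homomorphism on $\fO$. If $z$ is unramified outside $S'$, this homomorphism kills the image of $\prod_{v\notin S'}U_v$. The definition of $V_{S'}$ then gives
\begin{equation}\label{eq:rec}
\sum_{v\in S'}z^{(v)}=0 .
\end{equation}

\begin{lem}\label{lem:loc}
For every crossed homomorphism $u:G_{k_v}\to Z$, we have $t_{V_{S'}}(\delta u^{(v)})=\inv_v(\delta u)$.
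\end{lem}

\begin{proof}
Write $t_v(u)$ for the left hand side. By naturality it does not change when $S'$ is enlarged. Both sides are additive in $u$. If $\delta u=0$, then $u$ lifts to $J^0$ and both sides vanish. Since $\inv_v$ is injective on $H^2(k_v,\mu)$, it suffices to check one $u$ for each possible invariant.

Let $v$ be finite and let $\zeta$ generate $\mu$. The map $\pi:\Lambda\to\mu$, $1\mapsto\zeta$, extends to $\Q[G]\to J^0$ and so induces $\bar\pi:\Q[G]/\Lambda\to Z$. Let $\chi:G_{K_w}\to\Q/\Z$ be a character, viewed also on $K_w^\times$. By Shapiro's lemma there is a crossed homomorphism $u_\chi:G_{k_v}\to\Q[D_v]/\Z[D_v]$ whose coefficient of $1$ restricts to $\chi$ on $G_{K_w}$. Put $u=\bar\pi u_\chi$. Then
\[
\delta u=\pi_*\delta u_\chi=\operatorname{cor}_{K_w/k_v}(\zeta\cup\delta\chi),
\]
which has invariant $\chi(\zeta)$ by local class field theory. On the other hand, $\delta u_\chi^{(v)}\in\Ext^1_\Lambda(V_{S'},\Lambda)$ is $\chi|_\mu$, because $\mu$ is embedded diagonally. Thus $\delta u^{(v)}=\zeta\otimes\chi|_\mu$ and $t_v(u)=\chi(\zeta)$. As $\chi$ varies, $\chi(\zeta)$ takes every value of order dividing $\#\mu$.

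Let $v$ be infinite. Take the class in $H^2(k,\mu)$ of a quaternion algebra ramified exactly at $v$ and one finite prime $v'$. By \eqref{eq:Tate} it is $\delta u$ for some $u:G_k\to Z$. After enlarging $S'$, \eqref{eq:rec} gives $t_v(u)=-t_{v'}(u)=1/2$, as required.
\end{proof}

\begin{prop}\label{prop:tr}
Let $S'$ be large for $\emptyset$. Let $\xi'\in\Ext^1_\Lambda(W_{S'},\mu)$ be the unique class restricting to $\xi$ (see \eqref{eq:split}). Then $\tr(\xi)=t_{V_{S'}}(\Psi^*\xi')$.
\end{prop}

\begin{proof}
The right hand side does not change when $S'$ is enlarged, so we may assume that $z$ is unramified outside $S'$. The map $\sum_{v\in S'}z_v$ sends $W_{S'}$ into $Z$ and represents $\xi'$. By \eqref{eq:rec}, the class $\Psi^*\xi'$ is therefore represented by $\sum_{v\in S'}(z_v-z)^{(v)}$. Now apply Lemma \ref{lem:loc} to each term.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
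Take $S'$ large for $T'$. It is then large for $T$ and for $\emptyset$. By \eqref{eq:split}, adding a free summand to the presentation of $W_S$ gives a presentation of $W_{S'}$ with the same $N$ and, up to sign, the same bracket.

Write its pull-back to $V_{S'}$ as $c'\otimes\iota$. For $\phi\in\Hom_\Lambda(N,\mu)$, Proposition \ref{prop:tr} gives
\[
\tr(\xi_\phi)=t_{V_{S'}}(\phi(c')\otimes\iota)=\iota(\phi(c')).
\]
So $c'\equiv c$ modulo $\fa N$ by \eqref{eq:c}, and the pull-back to $V_{S'}^T$ is $c\otimes\iota|_{\mu_T}$. The theorem now follows from Proposition \ref{prop:key}, applied to \eqref{eq:RW}, and Proposition \ref{prop:det}.
\end{proof}

\section{Computation of the local factors}\label{sec:local}

In this section we prove Theorem \ref{thm:2} and Proposition \ref{prop:const}. We fix a finite prime $v$ and use the notation of \S\ref{ss:2}.

\subsection{A presentation of $W_v$}

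Let $F_v$ be the free $\Lambda$-module on $X_0,\dots,X_s$. Let $N_v$ be the kernel of the map $F_v\to W_v$, $X_i\mapsto\langle\sigma_i\rangle$. Put $\rho_{il}=\tau_iX_l-\tau_lX_i$.

\begin{lem}\label{lem:pres}
The module $N_v$ is generated by the elements $\nu_lX_l$ and $\rho_{il}$. Integers satisfying \eqref{eq:ab} exist. For any such integers, put
\[
c^v=\sum_la_l\nu_lX_l+\sum_{i<l}b_{il}\rho_{il}=\sum_{l=0}^sc_lX_l .
\]
Then the pull-back of this presentation along $V_{S'}\to W_v$ is $c^v\otimes\iota$.
\end{lem}

\begin{proof}
Let $\mathcal F$ be the free group on $g_0,\dots,g_s$, mapped to $\Gamma_v$ by $g_i\mapsto\sigma_i$. Then $Y(\mathcal F)=F_v$. Let $\cK\subset\cK'$ be the kernels of $\mathcal F\to\Gamma_v$ and $\mathcal F\to G$. As $\cK'/\cK$ is cyclic, we have $[\cK',\cK']=[\cK',\cK]$. So \eqref{eq:Y} gives
\[
N_v=\Ind_{D_v}^G\bigl(\cK/[\cK',\cK]\bigr).
\]
The relators $g_l^{n_l}$ and $g_ig_lg_i^{-1}g_l^{-1}$ map to $\nu_lX_l$ and $\rho_{il}$, which proves the first claim.

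We also obtain $\Hom_\Lambda(N_v,\mu)=\Hom_{\mathcal F}(\cK,\mu)$. This group classifies the extensions $E$ of $\Gamma_v$ by $\mu$ together with lifts $u_i$. The pair attached to $\phi$ satisfies
\[
u_l^{n_l}=\phi(\nu_lX_l),\qquad u_iu_lu_i^{-1}u_l^{-1}=\phi(\rho_{il}).
\]
Explicitly, let $0\to\mu\to P\to W_v\to0$ be the push-out along $\phi$. Then
\[
E_\phi=\{(x,\gamma)\in P\rtimes\Gamma_v\mid x\text{ lifts }\langle\gamma\rangle\},\qquad u_i=(X_i,\sigma_i).
\]
Hence, if $u:W_v\to Z$ represents $P$, the class of $E_\phi$ is $\delta u\in H^2(\Gamma_v,\mu)$.

Write the pull-back in the statement as $c'\otimes\iota$. Lemma \ref{lem:loc} gives $\inv_v(E_\phi)=\iota(\phi(c'))$ for all $\phi$. So \eqref{eq:ab} says exactly that $c^v\equiv c'$ modulo $\fa N_v$. This congruence can be solved in integers because $\Z\to\Lambda/\fa$ is surjective.
\end{proof}

\subsection{The minors}

\begin{prop}\label{prop:minors}
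We have $\cA(W_v,\lambda_v)=\cA_v$. After inverting $2$, we also have $\cC(W_v,\lambda_v,c^v)=\cC_v$.
\end{prop}

The first formula amounts to \cite[Theorem 1.4]{AK}; we reprove it on the way to the second. Minors of related matrices are studied in \cite{GKT}.

\begin{proof}
We work in the exterior algebra of $Q\otimes F_v$. For $A\subset\{0,\dots,s\}$, let $X_A$ be the wedge product of the $X_i$ with $i\in A$, in increasing order. Put $\Omega=X_{\{0,\dots,s\}}$. Let $\partial$ be the Koszul differential with $\partial X_i=\tau_i$. Then $\rho_{il}=\partial(X_i\wedge X_l)$ and $\partial N_v=0$.

By \eqref{eq:W} we have $\partial=\varepsilon_v\lambda_v$ on $F_v$, and $e_v\lambda_v(X_0)=-e_v$. Since $f\wedge\partial\Omega=(\partial f)\Omega$ for $f\in F_v$, formula \eqref{eq:det} yields
\begin{equation}\label{eq:two}
[\partial\Omega]=\varepsilon_v,\qquad[\nu_1X_1\wedge\dots\wedge\nu_sX_s]=-\nu_{I_v}.
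\end{equation}

Let $\cR^n$ be the $R$-span of the products of $n$ of the $\rho_{il}$. If $\#A\ge2$ and $\tau^m=\prod_{i\in A}\tau_i^{m_i}$ is a monomial of degree $\#A-2$, we claim that
\begin{equation}\label{eq:tree}
\tau^mX_A\in\ext^2F_v\wedge\cR^{\#A-2},\qquad\tau^m\partial X_A\in\cR^{\#A-1}.
\end{equation}
The second assertion follows from the first by applying $\partial$, and the first is trivial for $\#A=2$. For $\#A>2$, choose $i,l\in A$ with $m_i>0$ and $m_l=0$. Then $\tau_iX_A=\pm X_{A\setminus\{l\}}\wedge\rho_{il}$, and induction proves the claim.

We now sort the products of generators of $N_v$ by the set $L$ of those $l$ for which $\nu_lX_l$ occurs. Put $y_L=\nu_LX_L$, $B=\{0,\dots,s\}\setminus L$, and $h=\#B=s+1-\#L$. Note that $\partial y_L=0$, and that $\nu_L\tau_l=0$ for $l\in L$.

For $\cA(W_v,\lambda_v)$ we need the brackets of $y_L\wedge\cR^{h-1}$. If $h=1$ we get $(\nu_{I_v})$. If $h\ge2$, then \eqref{eq:tree} for $A=B$ gives
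\[
y_L\wedge\cR^{h-1}=\partial\bigl(y_L\wedge\ext^2F_v\wedge\cR^{h-2}\bigr)=\nu_L\II_v^{h-2}\,\partial\Omega .
\]
Together with \eqref{eq:two}, this proves the first formula.

For $\cC(W_v,\lambda_v,c^v)$ we need the brackets of $c^v\wedge y_L\wedge\cR^{h-2}$ for $h\ge2$. If $B=\{0,l\}$, then $c^v\wedge y_L=(a_l\nu_lX_l+b_{0l}\rho_{0l})\wedge y_L$. By \eqref{eq:two} its bracket is $\pm(b_{0l}\varepsilon_v\nu_L-a_l\nu_{I_v})$.

Let $h\ge3$, and define an ideal $\cP$ by $\cP\Omega=c^v\wedge y_L\wedge\ext^2F_v\wedge\cR^{h-3}$. Applying $\partial$, we see that the brackets in question generate $\varepsilon_v\cP$. It remains to show that, with $2$ inverted,
\[
\cP=\nu_L\,(c_i\mid i\in B)\,\II_v^{h-3}.
\]
The inclusion $\subset$ is clear. For the converse, only monomials in the $\tau_i$ with $i\in B$ matter. Taking $A=B\setminus\{i\}$ in \eqref{eq:tree} shows that $\cP$ contains $\nu_Lc_i$ times every such monomial of degree $h-3$ not involving $\tau_i$. The remaining generators are
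\[
t_i=\nu_Lc_i\tau_i\tau^m\qquad(i\in B),
\]
where $\tau^m=\prod_{i\in B}\tau_i^{m_i}$ has degree $h-4$. Fix $m$, and note that $\sum_{i\in B}(1-m_i)=4$.

Suppose that $A\subset B$ satisfies $\sum_{i\in A}(1-m_i)=2$. Then so does $A'=B\setminus A$, and \eqref{eq:tree} applies to both sets. Since $X_i\wedge\partial X_A=\tau_iX_A$ for $i\in A$, we obtain
\[
\Bigl(\sum_{i\in A}t_i\Bigr)\Omega=\pm\tau^m\,c^v\wedge y_L\wedge\partial X_A\wedge X_{A'}\in\cP\Omega .
\]
The set $B_0=\{i\in B\mid m_i=0\}$ has $4+\sum_{i\in B\setminus B_0}(m_i-1)$ elements. Taking for $A$ the two-element subsets of $B_0$, we get $t_i+t_l\in\cP$ for distinct $i,l\in B_0$. As $\#B_0\ge3$ and $2$ is invertible, it follows that $t_i\in\cP$ for $i\in B_0$. For $i\in B\setminus B_0$, let $A$ consist of $i$ and $m_i+1$ elements of $B_0$. This gives $t_i\in\cP$ as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
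We localize at a maximal ideal $\fm\ne\fm_2$, viewed as an ideal of $\Lambda$ containing $1+j$. Then $\Delta G=\Lambda$. Take $S'$ large for $T'$, and choose a section of the surjection $\bigoplus_{v\in S'}W_v\to\Delta G$. Together with $\Psi$ it gives a map
\[
\widetilde\Psi:V_{S'}^T\oplus\Lambda\to\bigoplus_{v\in S'}W_v
\]
with cokernel $\Cl_K^T$. We give the target the trivialization $\lambda=(\lambda_v)_{v\in S'}$.

Over $Q$, the surjection onto $\Delta G$ is $\sum_{v\mid\infty}\lambda_v+\sum_{v\nmid\infty}\varepsilon_v\lambda_v$. Replacing $\lambda_{v_0}$ by this sum is a unipotent change, after which $\lambda\widetilde\Psi$ is block triangular with diagonal blocks $\lambda_{S'}\Psi$ and $1$. So $\cA(V_{S'}^T\oplus\Lambda,\lambda\widetilde\Psi)=\omega_T^{-1}R$ by Proposition \ref{prop:det}.

We apply Proposition \ref{prop:key} to the direct sum of the local presentations, and use Lemmas \ref{lem:br}(2) and \ref{lem:pres}. For infinite $v$, the module $W_v$ is generated by $1-j$, and $\lambda_v(1-j)=2$ in $Q$. So this place has $\cA=\frac12R$ and $\cC=0$. An unramified finite prime has $\cA=R$ and $\cC=0$.

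If $2\notin\fm$, Proposition \ref{prop:minors} now gives the theorem. If $2\in\fm$, then $\fa\not\subset\fm$, because $G$ acts trivially on $\mu/\mu^2$. In this case $\fa_T$ is the unit ideal, the terms involving $\cC$ are redundant on both sides, and the first formula of Proposition \ref{prop:minors} suffices.
\end{proof}

\subsection{The constants}

\begin{proof}[Proof of Proposition \ref{prop:const}]
Only the class of $c^v$ in $\Z_p\otimes N_v/\fa N_v$ matters, and only up to a factor in $\Z_p^\times$. This class is dual to the character $\phi\mapsto\inv_v(E_\phi)$ of $\Hom_\Lambda(N_v,\mu(p))$.

(1) It suffices to show $H^2(\Gamma_v,\mu(p))=0$. If $p\nmid\#I_v$, this follows from $\Gamma_v/I_v\simeq\Z$. If $\mu_p\not\subset k_v$, there is $\gamma\in\Gamma_v$ such that $\gamma-1$ is bijective on $\mu(p)$. Since $\gamma$ is central, $\gamma-1$ also kills the cohomology.

(2) We are free to choose the decomposition of $I_v$, and $\cA_v$ does not depend on it. Let $\sigma_1$ generate the Sylow $p$-subgroup, which is cyclic of order $n_1\mid q_v-1$. Let $I'$ be the product of the other factors. Put
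\[
c'=\rho_{01}+\frac{q_v-1}{n_1}\,\sigma_0\nu_1X_1 .
\]
In the extension $E_\phi$ of $\Gamma_v$ by $\mu(p)$ we have $\phi(c')=u_0u_1^{q_v}(u_1u_0)^{-1}$. The coordinates of $c'$ annihilate $\mu(p)$, on which $I_v$ acts trivially and $\sigma_0$ acts as $q_v^{-1}$. So this element does not depend on the lifts $u_0,u_1$.

Dividing $G_{k_v}$ and $\Gamma_v$ by the prime-to-$p$ parts of their inertia groups does not change the cohomology of $\mu(p)$. The resulting quotient $\Z_p\rtimes\widehat\Z$ of $G_{k_v}$ has generators $g_0,g_1$ lifting $\sigma_0,\sigma_1$, subject only to the conditions that $g_1$ is a pro-$p$ element and $g_1g_0=g_0g_1^{q_v}$. Hence $E_\phi$ splits over $G_{k_v}$ if and only if $\phi(c')=1$. Two characters of a finite $p$-group with the same kernel differ by a factor in $\Z_p^\times$. So we may replace $c^v$ by $c'$.

Consider a local factor of $\Z_p[G]$. If the idempotent of $I'$ vanishes there, then $e_v=0$ and $\fa\cA_v=(1)$, so there is nothing to prove. Otherwise $\tau_l=0$ and $\nu_l$ is a unit for $l\ge2$. Then $N_v$ is the direct sum of $\Lambda\nu_1X_1+\Lambda\rho_{01}$ and the free module on $X_2,\dots,X_s$. By Lemma \ref{lem:br}(2) and \eqref{eq:two}, the ideal $\cC(W_v,\lambda_v,c')$ is generated by
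\[
[c'\wedge X_2\wedge\dots\wedge X_s]=\varepsilon_v-(q_v-1)e_v\varphi_v^{-1}=1-q_ve_v\varphi_v^{-1}.
\]

(3) Apply \eqref{eq:ab} to the abelian extension with $u_l^{n_l}=\zeta$ and all other relators trivial. Its Brauer class is that of the cyclic algebra $(\chi_l,\zeta)$, which gives the first equation. For the cocycle $(\gamma,\gamma')\mapsto\zeta^{\chi_i(\gamma)\chi_l(\gamma')}$, the only non-trivial relator is $u_iu_lu_i^{-1}u_l^{-1}=\zeta$, which gives the second. Conversely, in any extension by the central subgroup $\mu(p)$, this commutator is killed by $n_i$ and $n_l$. So the two equations determine the right hand side of \eqref{eq:ab} for all such extensions.
\end{proof}

\section{The ordinary class group}\label{sec:appl}

\begin{proof}[Proof of Corollary \ref{cor:1}]
For (1), apply Proposition \ref{prop:const}(1) to the primes above $p$ and Proposition \ref{prop:const}(2) to the others.

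For (2), let $\psi$ be the Teichm\"uller character times a character of $p$-power order which is non-trivial on $I_v$. Then $\psi(e_v)=0$. By Proposition \ref{prop:const}(2), the image of the Fitting ideal under $\psi$ contains the non-zero fractional ideal $\psi(\omega\prod_{v'\ne v}\cA_{v'})$ of the discrete valuation ring $\Z_p[\psi]$. The image of $\omega\fa\prod_{v'}\cA_{v'}$ is this ideal multiplied by the proper ideal $\psi(\fa\cA_v)$, so it is strictly smaller.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:2}]
The group $G$ is cyclic, $\psi$ is faithful, and $\psi(\fa)$ generates the maximal ideal of $\OO$. For ramified $v$ we take $s=1$. Then $\psi(\cA_v)$ generates $\OO$ and $\psi(\cC_v)$ generates $b_{01}\OO$. By Proposition \ref{prop:const}(1), only the primes with $\mu_p\subset k_v$ contribute. For these, write $K_w=k_v(\alpha^{1/p})$. Since $\chi_0$ is unramified, Proposition \ref{prop:const}(3) shows that $b_{01}$ is a unit multiple of $\ord_v(\alpha)$ modulo $p$. The corollary follows by applying $\psi$ to Theorem \ref{thm:2}.
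\end{proof}

We end with an illustration of Theorem \ref{thm:1} at the exceptional ideal $\fm_2$.

\begin{eg}
Let $k=\Q$, $K=\Q(\mu_8)$, $T=\emptyset$, and $S=\{\infty,2\}$. Let $\sigma\in G$ act on $\mu_8$ by the fifth power. The odd characters of conductors $4$ and $8$ identify $R$ with $\{(a,b)\in\Z^2\mid a\equiv b\bmod2\}$, and $\omega=(1/2,1)$.

We have $W_S\simeq(1-j)\Lambda\oplus\Z$. So we may take $N=(1+j)\Lambda\oplus\Delta G$, and the bracket is half the second coordinate. The first term of Theorem \ref{thm:1} is then $2\Z\times2\Z=\fm_2$.

The group $\Ext^1_\Lambda(\Z,\mu_8)=H^1(G,\mu_8)$ has order $2$. It is generated by the Kummer class of $16$, whose trace is $\ord_2(16)/8=1/2$. Hence we may take $(\sigma-1)+2(j-1)$ as the second coordinate of $c$, and then $\omega[c]=(-1,-3)$. The two terms together generate $R$, in agreement with $\Cl_K=0$.
\end{eg}

\begin{thebibliography}{BBDS}

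\bibitem[AK]{AK} M.~Atsuta and T.~Kataoka, \emph{Fitting ideals of class groups for CM abelian extensions}, Algebra Number Theory 17 (2023), 1901--1924.

\bibitem[BBDS]{BBDS} D.~Bullach, D.~Burns, A.~Daoud and S.~Seo, \emph{Dirichlet $L$-series at $s=0$ and the scarcity of Euler systems}, arXiv:2111.14689.

\bibitem[DK]{DK} S.~Dasgupta and M.~Kakde, \emph{On the Brumer--Stark conjecture}, Ann. of Math. 197 (2023), 289--388.

\bibitem[DKS]{DKS} S.~Dasgupta, M.~Kakde and J.~Silliman, \emph{On the minus part of the equivariant Tamagawa number conjecture for an abelian CM extension of a totally real field}, arXiv:2312.09849.

\bibitem[Gre]{Gre} C.~Greither, \emph{Determining Fitting ideals of minus class groups via the equivariant Tamagawa number conjecture}, Compos. Math. 143 (2007), 1399--1426.

\bibitem[GKT]{GKT} C.~Greither, M.~Kurihara and H.~Tokio, \emph{The second syzygy of the trivial $G$-module, and an equivariant main conjecture}, Adv. Stud. Pure Math. 86 (2020).

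\bibitem[Kim]{Kim} M.~Kim, \emph{Arithmetic Chern--Simons theory I}, arXiv:1510.05818.

\bibitem[Ku1]{Kur11} M.~Kurihara, \emph{On stronger versions of Brumer's conjecture}, Tokyo J. Math. 34 (2011), no.~2.

\bibitem[Ku2]{Kur21} M.~Kurihara, \emph{Notes on the dual of the ideal class groups of CM-fields}, J. Th\'eor. Nombres Bordeaux 33 (2021); arXiv:2006.05803.

\bibitem[KM]{KM} M.~Kurihara and T.~Miura, \emph{Stickelberger ideals and Fitting ideals of class groups for abelian number fields}, Math. Ann. 350 (2011), 549--575.

\bibitem[PY]{PY} C.~D.~Popescu and W.~Yin, \emph{A sum formula for higher Fitting ideals and its arithmetic applications}, arXiv:2612.34549.

\bibitem[RW]{RW} J.~Ritter and A.~Weiss, \emph{A Tate sequence for global units}, Compositio Math. 102 (1996), 147--178.

\bibitem[SW]{SW} W.~Sawin and M.~M.~Wood, \emph{Distributions of unramified extensions of global fields}, arXiv:2602.21032.

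\bibitem[Ser]{Ser} J.-P.~Serre, \emph{Modular forms of weight one and Galois representations}, in: Algebraic Number Fields (Durham, 1975), Academic Press, 1977, 193--268.

\bibitem[Tat]{Tat} J.~Tate, \emph{Number theoretic background}, Proc. Sympos. Pure Math. 33, Part 2 (1979), 3--26.

\end{thebibliography}

\end{document}
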